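\documentclass[a4paper,11pt,leqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumerate}

\newcommand{\inv}{^{-1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Quasiregular mappings and BLD-mappings]{Quasiregular mappings are BLD-mappings in quasiconformal coordinates}
\author{Claude}
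\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-constant quasiregular mapping between closed manifolds of dimension $n\neq 4$ becomes a BLD-mapping after quasiconformal changes of coordinates in the domain and in the target. The same holds locally for all quasiregular mappings. As a corollary, the two classes have the same topological types and the same branch sets.
\end{abstract}

\maketitle

\section{Introduction}

Mappings of bounded length distortion were introduced by Martio and V\"ais\"al\"a \cite{MV} as a subclass of quasiregular mappings. We recall the two notions.

\begin{definition*}
A continuous mapping $f\colon M\to N$ between oriented Riemannian $n$-manifolds, $n\ge 2$, is \emph{quasiregular} if $f\in W^{1,n}_{\rm loc}$ and $\|Df\|^n\le KJ_f$ almost everywhere for some $K$. A quasiregular homeomorphism is \emph{quasiconformal}. A continuous, open and discrete mapping $f$ is a \emph{BLD-mapping} if for some $L\geq 1$ and all paths $\gamma$
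\begin{equation*}\tag{BLD}
L\inv \operatorname{length}(\gamma)\le \operatorname{length}(f\circ\gamma)\le L\operatorname{length}(\gamma).
\end{equation*}
\end{definition*}

Sense-preserving BLD-mappings are exactly the quasiregular mappings whose Jacobian is bounded away from zero and infinity \cite[Theorem 2.16]{MV}. Luisto \cite{Luisto} characterized BLD-mappings between complete locally compact path-metric spaces as the discrete Lipschitz quotient mappings, that is, the discrete mappings with
\begin{equation*}\tag{LQ}
B(f(x),L\inv r)\subset f(B(x,r))\subset B(f(x),Lr)\qquad\text{for all } x \text{ and } r.
\end{equation*}

Metrically, a general quasiregular mapping is far from BLD. It can change the Hausdorff dimension of its branch set, and it can have a different H\"older exponent on each sheet over the same point. In the plane all of this is a matter of coordinates: by Sto\"ilow's factorization, a non-constant quasiregular mapping is locally a winding map in suitable quasiconformal coordinates. In higher dimensions branch sets can be wild \cite{HR}, and there is no list of local models. Our main theorem says that the metric irregularity is nevertheless a matter of coordinates.

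\begin{theorem}\label{thm:main}
Let $f\colon M\to N$ be a continuous mapping between closed, connected, oriented Riemannian $n$-manifolds, $n\ne 4$. Then the following are equivalent:
\begin{enumerate}[(i)]
\item $f$ is a non-constant quasiregular mapping,
\item there are quasiconformal homeomorphisms $\phi\colon M\to M$ and $\psi\colon N\to N$ such that $\psi\circ f\circ\phi\inv$ is a sense-preserving BLD-mapping, and
\item there are quasiconformal homeomorphisms $\phi$ and $\psi$ such that $\psi\circ f\circ\phi\inv$ is a sense-preserving discrete Lipschitz quotient mapping.
\end{enumerate}
Moreover, $\phi$ and $\psi$ can be chosen arbitrarily close to the identity.
\end{theorem}

The new implication is $(i)\Rightarrow(ii)$. The closest earlier result known to us is the pullback factorization of Guo and Williams \cite{GW}, which writes a quasiregular mapping as a quasiconformal mapping onto an abstract metric space followed by a BLD-mapping. In Theorem \ref{thm:main} the intermediate space is the original Riemannian manifold. Luisto and Prywes \cite{LP} proved that a branched cover of the sphere is topologically equivalent to a piecewise linear map if the image of its branch set lies in a simplicial $(n-2)$-complex. We assume nothing about the branch set. As far as we know, it was not known for $n\ge3$ even whether every quasiregular mapping is locally \emph{topologically} equivalent to a BLD-mapping.

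We prove the theorem in the following more general form.

\begin{theorem}\label{thm:proper}
Let $f\colon M\to N$ be a proper non-constant quasiregular mapping between connected oriented Riemannian $n$-manifolds, $n\neq4$, and let $Z\subset N$ be compact. Then there are compactly supported quasiconformal homeomorphisms $\phi$ of $M$ and $\psi$ of $N$, arbitrarily close to the identity, such that $b=\psi\circ f\circ\phi\inv$ is BLD on $b\inv(W)$ for a neighbourhood $W$ of $\psi(Z)$.
\end{theorem}

A non-constant quasiregular mapping is proper on small normal neighbourhoods \cite[Lemma I.4.9]{Rickman}. Hence we obtain a local normal form.

\begin{corollary}\label{cor:local}
Let $n\neq 4$. Near every point of its domain, a non-constant quasiregular mapping has the form $\psi\inv\circ b\circ\phi$, where $\phi$ and $\psi$ are quasiconformal and $b$ is BLD.
\end{corollary}

Martio, Rickman and V\"ais\"al\"a \cite{MRV} and Heinonen and Semmes \cite[Question 28]{HS} asked whether branched covers are topologically equivalent to quasiregular mappings. A recent preprint \cite{Yu} shows that not all of them are. Theorem \ref{thm:main} identifies those that are with a purely metric class.

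\begin{corollary}\label{cor:top}
Let $M$ and $N$ be as in Theorem \ref{thm:main}. A branched cover $M\to N$ is topologically equivalent to a quasiregular mapping if and only if it is topologically equivalent to a BLD-mapping. The branch set of every non-constant quasiregular mapping $M\to N$ is a quasiconformal image of the branch set of a BLD-mapping.
\end{corollary}

By \cite{Luisto}, a discrete limit of $L$-BLD-mappings with $L$ fixed is again $L$-BLD. The last assertion of Theorem \ref{thm:main} describes what happens when $L$ is allowed to vary.

\begin{corollary}\label{cor:limit}
Let $M$ and $N$ be as in Theorem \ref{thm:main}. Every non-constant quasiregular mapping $f\colon M\to N$ is a uniform limit of BLD-mappings that are quasiconformally equivalent to $f$.
\end{corollary}

The proof has three parts. First we construct one weight on the target which blows up along the branch values, and whose pullback blows up along the branch set on all sheets simultaneously (Proposition \ref{prop:weight}). Then we realize the two weights by quasiconformal mappings (Proposition \ref{prop:size}). After these changes of coordinates the mapping preserves the sizes of balls centred on a porous set containing the branch set. Finally we correct the mapping in the complement of that set, using the approximation theorem of Tukia and V\"ais\"al\"a \cite{TV}, which rests on the work of Sullivan \cite{Sullivan}.

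The second part belongs to the circle of the quasiconformal Jacobian problem \cite{BHS}. Earlier constructions of quasiconformal mappings that expand a thin set are due to David and Toro \cite{DT} and Bishop \cite{Bishop99}, and Bonk and Heinonen \cite{BH} used such mappings to produce smooth quasiregular mappings with branching. Not every $A_1$-weight can be realized \cite{Bishop07}, so the hypotheses matter. We give a complete proof of the statement that we need. It uses the corrugations of Nash and Kuiper \cite{Nash,Kuiper} and a version of the width functions of Alberti, Cs\"ornyei and Preiss \cite{ACP}.

\begin{remark}
We do not know whether Theorem \ref{thm:main} holds for $n=4$. The restriction enters only through \cite{TV}; what survives in dimension four is stated in Remark \ref{rem:four}. Some compactness is necessary: BLD-mappings $\R^n\to\R^n$ are surjective, so the Zorich map is not topologically equivalent to one.
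\end{remark}

\section{Preliminary notions}

We write $|A|$ for Lebesgue measure, $\avg_A$ for the mean value over $A$, $d_E=\dist(\cdot,E)$ and $N_t(E)=\{d_E<t\}$. The letters $C$ and $c$ denote positive constants, and $a\approx b$ means $ca\le b\le Ca$. An estimate for \emph{small} radii holds for all radii below a threshold that is uniform in the centre. The branch set of $g$ is $B_g$. We use the basic theory of quasiregular mappings \cite{Rickman} freely, in particular openness, discreteness, normal families, the area formula and the fact that $J_g>0$ almost everywhere. We also use the quasisymmetry of quasiconformal mappings.

The first lemma collects standard consequences of bounded multiplicity; compare \cite{Sarvas,BH} for (Q3). Like the second, it transfers to manifolds by charts.

\begin{lemma}\label{lem:Q}
Let $U\subset\R^n$ be open, let $g\colon U\to\R^n$ be quasiregular and non-constant on each component, and let $X\subset U$ be compact. Put $\ell(x,r)=\diam g(B(x,r))$. There is $a>0$ such that for $x\in X$, small $r\le R$ and $B=B(x,r)$:
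\begin{enumerate}[\rm(Q1)]
\item $\ell(x,2r)\le C\ell(x,r)$;
\item $B(g(x),c\,\ell(x,r))\subset g(B)$;
\item $B$ contains a ball of radius $cr$ that does not meet $B_g$;
\item $\int_BJ_g\approx\ell(x,r)^n$, and for measurable $A\subset B$,
\[
c\Big(\frac{|A|}{|B|}\Big)^{1/a}\le\frac{\int_AJ_g}{\int_BJ_g}\le C\Big(\frac{|A|}{|B|}\Big)^{a};
\]
\item $c(r/R)^{1/a}\le \ell(x,r)/\ell(x,R)\le C(r/R)^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The multiplicity of $g$ is bounded on a compact neighbourhood of $X$, and we prove the estimates on such a neighbourhood. Let $m(r)$ be the maximum of $|g-g(x)|$ on $\overline B(x,r)$. Since $g$ is open, there is a continuum joining $\partial B(x,2r)$ to $\partial B(x,4r)$ on which $|g-g(x)|\ge m(2r)/2$. The paths in $B(x,4r)$ that join it to $\overline B(x,r)$ have modulus at least $c(n)$. The $K_O$-inequality \cite[II.2.4]{Rickman} now gives $m(2r)\le Cm(r)$, which is (Q1).

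By (Q1), the mappings $z\mapsto (g(x+rz)-g(x))/\ell(x,r)$ form a normal family on $B(0,2)$ whose limits are non-constant and quasiregular. A limit is open, discrete and sense-preserving, and it is injective on some ball in $B(0,1)$. By the stability of the topological degree, mappings close to the limit cover a fixed ball around $0$ and are injective on a fixed ball. This proves (Q2) and (Q3) by compactness.

The area formula gives $\int_BJ_g\le C\ell(x,r)^n$. The oscillation estimate for monotone $W^{1,n}$-mappings gives $\ell(x,r/2)^n\le C\int_BJ_g$. By (Q1) we get the first part of (Q4), and $J_g$ is doubling. The weak reverse H\"older inequality for $J_g$ \cite{BI} is therefore a reverse H\"older inequality, and the second part of (Q4) is the $A_\infty$-property \cite{CF}. Finally, (Q5) follows from (Q4).
\end{proof}

A compact set $E\subset\R^n$ is \emph{porous} if every ball of radius $r\le1$ contains a ball of radius $cr$ that does not meet $E$. It is \emph{$\beta$-thin}, $0<\beta\le1$, if
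\[
|N_t(E)\cap B(x,r)|\le C(t/r)^\beta r^n\qquad\text{for } x\in\R^n,\ 0<t\le r\le1.
\]
Equivalently, a $t$-separated subset of $E\cap B(x,r)$ has at most $C(r/t)^{n-\beta}$ points. A compact set is porous if and only if it is $\beta$-thin for some $\beta$ \cite[Theorem 5.2]{Luukkainen}.

\begin{lemma}\label{lem:porous}
Let $g$ and $X$ be as in Lemma \ref{lem:Q}. If $E\subset X$ is porous, so is $g(E)$. If $E'$ is porous, so is $X\cap g\inv(E')$. In particular $g(B_g\cap X)$ is porous.
\end{lemma}

\begin{proof}
Let $y_i=g(x_i)$, $x_i\in E$, be $t$-separated points in $B(y,T)$, where $t\le T$ are small. Choose $r_i$ and $R_i$ with $\ell(x_i,r_i)=t/3$ and $\ell(x_i,R_i)=T$. The balls $B(x_i,r_i)$ are disjoint, and $r_i\le sR_i$ with $s=C(t/T)^a$ by (Q5).

Select a disjoint subfamily $B_j=B(x_j,R_j)$ such that each $B(x_i,R_i)$ lies in some $3B_j$ with $R_i\le R_j$. We have $\int_{B_j}J_g\ge cT^n$ and $g(B_j)\subset B(y,2T)$, so the number of the $B_j$ is bounded. The balls $B(x_i,r_i)$ assigned to $B_j$ lie in $3B_j\cap N_{sR_j}(E)$. If $E$ is $\beta$-thin, (Q4) shows that there are at most $Cs^{a\beta}(T/t)^n$ of them. Thus $g(E)$ is porous.

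For the second claim let $x\in X$. By (Q2) there is $z\in B(x,r/2)$ with $d_{E'}(g(z))\ge c\,\ell(x,r)$. By (Q5), a ball $B(z,c'r)$ does not meet $g\inv(E')$. The last claim follows from the first and (Q3).
\end{proof}

The quasihyperbolic metric $k_D$ of a domain $D\subsetneq\R^n$ has the length element $|dx|/\dist(x,\partial D)$. Quasiconformal mappings and their inverses are uniformly continuous in these metrics, with a modulus depending only on $n$ and $K$ \cite{GO}. Hence the following is a special case of \cite[Theorem 7.12]{TV}.

\begin{theorem*}[Tukia and V\"ais\"al\"a]
Let $n\neq4$ and let $g\colon D\to D'$ be a $K$-quasiconformal homeomorphism between proper subdomains of $\R^n$. Then there is a homeomorphism $G\colon D\to D'$ with $k_{D'}(G(x),g(x))\le1$ for all $x$, which is $L$-bi-Lipschitz in the quasihyperbolic metrics, where $L=L(n,K)$.
\end{theorem*}

\subsection{Steep weights}

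\begin{definition}
Let $E\subset\R^n$ be porous. An integrable, almost everywhere positive function $w$ on a neighbourhood of $E$ is \emph{steep along $E$} if there is $\kappa>0$ such that
\begin{equation}\label{eq:steep}
\avg_{B(x,r)}w\le C\,(d_E(y)/r)^\kappa\,w(y)
\end{equation}
for all $x\in E$, all small $r$, and almost every $y\in B(x,r)$.
\end{definition}

\begin{lemma}\label{lem:steep}
Let $w$ be steep along $E$ and let $\mu=w\,dx$. There is $\beta>0$ such that for $x\in E$ and small $r\le R$,
\begin{align}
\mu(B(x,r))&\ge c\,(r/R)^{n-\kappa}\mu(B(x,R)),\label{eq:growth}\\
\mu(B(x,R)\cap N_r(E))&\le C\,(r/R)^\beta\mu(B(x,R)).\label{eq:decay}
\end{align}
\end{lemma}

\begin{proof}
Integrating \eqref{eq:steep} for $B(x,R)$ over $B(x,r)$ gives \eqref{eq:growth}. In particular $\mu$ is doubling on balls centred on $E$.

For $t\le R$ let $V_t$ be the $t$-neighbourhood of $E\cap\overline B(x,2R)$, and let $B_i$ be a maximal disjoint family of balls of radius $t$ centred on this set. Then $\mu(V_t)\le C\sum\mu(B_i)$. Each $B_i$ contains a ball of radius $ct$ on which $d_E\ge ct$, and by \eqref{eq:steep} this ball has measure at least $c'\mu(B_i)$. Hence $\mu(V_{ct})\le(1-c'')\mu(V_t)$. Iteration gives \eqref{eq:decay}.
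\end{proof}

The next proposition is where all sheets of the mapping are treated at once. The proof is an iteration in the manner of Rubio de Francia \cite{RdF}.

\begin{proposition}\label{prop:weight}
Let $g\colon U\to V$ be a proper quasiregular mapping between open subsets of $\R^n$, non-constant on each component. Let $E'\subset V$ be porous and put $E=g\inv(E')$. Then there is a weight $v$, steep along $E'$, such that $g^*v=(v\circ g)J_g$ is steep along $E$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:porous}, both $E$ and $E'$ are $\beta$-thin for some $\beta$. Fix $\kappa=\beta/4$, $\gamma=a\beta/4$, and a small $r_0$. For $X=E$ or $X=E'$ let $\mathcal B(X)$ consist of the balls $B(x,2r)$, where $r=2^{-j}r_0$, $j\ge0$, and $x$ runs through a maximal $r$-separated subset of $X$. Write $r_B$ for the radius of $B$ and define
\[
T_Xh=\sum_{B\in\mathcal B(X)}(r_B/d_X)^\kappa\,\mathbf 1_B\,\avg_Bh .
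\]
Every small ball centred on $X$ lies in a ball of $\mathcal B(X)$ of comparable radius. Thus a positive function $h$ with $T_Xh\le Ch$ is steep along $X$.

Put $\omega=d_{E'}^{-\gamma}$. We claim that $T_E$ is bounded on $L^1(\omega\circ g\,dx)$. By Fubini's theorem it suffices to show that for $x\notin E$,
\begin{equation}\label{eq:dual}
\sum_{x\in B\in\mathcal B(E)}\avg_B\big[(r_B/d_E)^\kappa\,\omega\circ g\big]\le C\,\omega(g(x)).
\end{equation}
Let $B\in\mathcal B(E)$ and $\ell_B=\diam g(B)$. Since $E$ is thin, $\avg_B(r_B/d_E)^{2\kappa}\le C$. Since $E'$ is thin and $g$ has bounded multiplicity near $E$, the integral of $J_g$ over $B\cap g\inv(N_t(E'))$ is at most $C(t/\ell_B)^\beta\ell_B^n$. By (Q4) this set has measure at most $C(t/\ell_B)^{a\beta}|B|$. Hence $\avg_B(\omega\circ g)^2\le C\ell_B^{-2\gamma}$, and by the Cauchy--Schwarz inequality the term of $B$ in \eqref{eq:dual} is at most $C\ell_B^{-\gamma}$.

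If $x\in B$, then $\ell_B\ge d_{E'}(g(x))$ and $\ell_B\approx\ell(x,r_B)$. Boundedly many balls of each radius contain $x$, and $\ell(x,r_B)$ grows geometrically with $r_B$ by (Q5). This proves \eqref{eq:dual}. The same argument, with $g$ replaced by the identity, shows that $T_{E'}$ is bounded on $L^1(\omega\,dy)$.

Let $W$ be a neighbourhood of $E'$, compactly contained in $V$, which contains the balls of $\mathcal B(E')$ and the images of the balls of $\mathcal B(E)$. Put
\[
g_*h(y)=\sum_{x\in g\inv(y)}\frac{h(x)}{J_g(x)},\qquad Tv=T_{E'}v+g_*T_E(g^*v).
\]
By the area formula, $T$ is a bounded positive operator on $L^1(W,\omega\,dy)$, and this space contains the constants. The function $v=\sum_{j\ge0}(2\|T\|)^{-j}T^j1$ satisfies $v\ge1$ and $Tv\le2\|T\|v$. In particular $T_{E'}v\le Cv$. Since $h\le g^*g_*h$ for $h\ge0$, we also have $T_E(g^*v)\le g^*(Tv)\le Cg^*v$.
\end{proof}

\section{Quasiconformal mappings of prescribed size}

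A quasiconformal homeomorphism $\phi$ of $\R^n$ is \emph{regular off $E$} if $J_\phi$ is almost everywhere comparable to a constant on each ball $B(y,d_E(y)/2)$, with uniform comparison constants. If $\phi$ is regular off $E$ and $\phi'$ is regular off $\phi(E)$, then $\phi'\circ\phi$ is regular off $E$, by quasisymmetry. We call $\phi$ \emph{$\delta$-small} if $\phi=\id$ outside $N_\delta(E)$ and $|\phi-\id|<\delta$.

\begin{proposition}\label{prop:size}
Let $w$ be steep along a porous set $E\subset\R^n$, and let $\delta>0$. Then there is a $\delta$-small quasiconformal homeomorphism $\phi$ of $\R^n$, regular off $E$, such that
\[
\big(\diam\phi(B(x,r))\big)^n\approx\int_{B(x,r)}w\qquad\text{for $x\in E$ and small $r$.}
\]
\end{proposition}

We deduce this from the case of slow growth. It is essential that the exponent $\theta$ below does not depend on the constant in the definition of thinness.

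\begin{lemma}\label{lem:slow}
For every $\beta\in(0,1]$ there is $\theta=\theta(n,\beta)>0$ with the following property. Let $E\subset\R^n$ be $\beta$-thin. Let $\rho(x,r)>0$ be defined for $x\in E$ and small $r$, and suppose that for some $\kappa>0$,
\begin{gather}
\rho(x,r)\le C\rho(y,r)\quad\text{if }|x-y|\le r,\label{eq:G1}\\
c\,(R/r)^\kappa\le\rho(x,r)/\rho(x,R)\le C\,(R/r)^\theta\quad\text{if }r\le R.\label{eq:G2}
\end{gather}
Then for every $\delta>0$ there is a $\delta$-small quasiconformal homeomorphism $\phi$, regular off $E$, with $\diam\phi(B(x,r))\approx r\rho(x,r)$ for $x\in E$ and small $r$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:size}, assuming Lemma \ref{lem:slow}]
Let $\mu=w\,dx$, and choose $\beta$ so that $E$ is $\beta$-thin and \eqref{eq:decay} holds. For $x\in E$ and $0\le\tau\le1$ put
\[
\Theta(x,r)=r^{-n}\mu(B(x,r)),\qquad \ell_\tau(x,r)=r\,\Theta(x,r)^{\tau/n}.
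\]
The function $\ell_\tau(x,\cdot)$ is continuous and strictly increasing. By Lemma \ref{lem:steep}, $\Theta(x,r)\approx\Theta(y,r)$ when $|x-y|\le r$, and for $r\le R$,
\begin{equation}\label{eq:theta}
c\Big(\frac Rr\Big)^{\kappa}\le\frac{\Theta(x,r)}{\Theta(x,R)}\le \Big(\frac Rr\Big)^{n},\qquad
c\,\frac rR\le\frac{\ell_\tau(x,r)}{\ell_\tau(x,R)}\le C\Big(\frac rR\Big)^{\beta/n}.
\end{equation}

Suppose that $\phi$ is quasiconformal, regular off $E$, and $\diam\phi(B(x,r))\approx\ell_\tau(x,r)$. The identity has these properties for $\tau=0$. We claim that $\phi(E)$ is $\beta$-thin, with the same $\beta$.

Let $\phi(x_1),\dots,\phi(x_m)$ be $t$-separated points of $\phi(E)$ in $B(\phi(x),T)$, where $x\in E$ and $t\le T$ are small. Choose $r_i$ with $\ell_\tau(x_i,r_i)=ct$, where $c$ is so small that the balls $B_i=B(x_i,r_i)$ are disjoint. By quasisymmetry they lie in a ball $B(x,R)$ with $\ell_\tau(x,R)\approx T$. By \eqref{eq:theta}, $r_i\le CRt/T$. H\"older's inequality, the thinness of $E$ and \eqref{eq:decay} give
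\[
mt^n\le C\Big(\sum|B_i|\Big)^{1-\tau}\Big(\sum\mu(B_i)\Big)^{\tau}\le C(t/T)^\beta\,\ell_\tau(x,R)^n\le C(t/T)^\beta T^n.
\]
This proves the claim.

For $0<\sigma\le\theta(n,\beta)\beta/n$ define $\rho$ on $\phi(E)$ by
\[
\rho\big(\phi(x),\ell_\tau(x,r)\big)=\Theta(x,r)^{\sigma/n}.
\]
Condition \eqref{eq:G1} follows from quasisymmetry and doubling, and \eqref{eq:G2} follows from \eqref{eq:theta}, with $\kappa\sigma/n$ in place of $\kappa$. Lemma \ref{lem:slow} gives a mapping $\phi'$ such that $\phi'\circ\phi$ has the properties of $\phi$ with $\tau+\sigma$ in place of $\tau$. The admissible step $\sigma$ does not depend on $\tau$, so we reach $\tau=1$ in finitely many steps. Choosing the successive mappings small enough makes the composition $\delta$-small.
\end{proof}

\subsection{Making a thin set sparse on all segments}

In the rest of this section $\Lambda$ is a large parameter, and
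\begin{equation}\label{eq:param}
\eta=\Lambda^{-3n},\quad H=\eta^{-2/\beta},\quad L=\Lambda\eta^{-3},\quad \eps=\frac{\eta}{LH},\quad \Delta=\eps^{-5}.
\end{equation}
These are powers of $\Lambda$ with exponents depending only on $n$ and $\beta$. The constants $C$, $c$, and those in $O(\cdot)$, do not depend on $\Lambda$.

\begin{lemma}\label{lem:stir}
Let $F\subset\R^n$ be $\beta$-thin, and let $\Lambda$ be large in terms of $n$, $\beta$ and the thinness constant. For every $s\le1$ there is a smooth diffeomorphism $S$ of $\R^n$, equal to the identity outside $N_{C\Lambda s}(F)$, such that
\[
|S-\id|\le Cs,\qquad \|DS-I\|\le C/\Lambda,\qquad |D^2S|\le C/s,
\]
and every segment of length $Ls$ meets $N_{2s/H}(S(F))$ in a set of length at most $2\eta Ls$.
\end{lemma}

\begin{proof}
Rescale so that $s=1$. Tile $\R^n$ by cubes of side $\Lambda$. For each cube $Q$ with $\dist(Q,F)\le\Lambda$, let $\chi_Q$ be a standard bump function equal to $1$ on $Q$ and supported in $2Q$. Let $z_Q$ be independent random vectors, uniformly distributed in the unit ball. Put
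\[
T(y)=y+\sum_Q\chi_Q(y)z_Q,\qquad S=T\inv .
\]
The derivative bounds hold for every outcome.

For each $y$, the probability that $T(y)\in N_{6/H}(F)$ is at most $\eta$. Indeed, it is zero unless $y$ lies in one of the chosen cubes $Q$. In that case, conditionally on the other vectors, $T(y)$ is uniformly distributed in a unit ball, and the probability is at most $CH^{-\beta}=C\eta^2$.

Consider the segments $I$ with endpoints in $(nH)\inv\Z^n$ and length in $[L-1,L+1]$. Let $X_I$ be the proportion of $I$ that $T$ maps into $N_{6/H}(F)$. Its mean is at most $\eta$. It depends on at most $CL/\Lambda$ of the vectors, and each of them affects it by at most $C\Lambda/L$. By the bounded differences inequality \cite{McDiarmid}, the event $X_I>2\eta$ has probability at most
\[
\exp(-c\eta^2L/\Lambda)=\exp(-c/\eta).
\]
Only finitely many of these events can occur, and each shares vectors with at most $C(LH)^{2n}$ others. By the Lov\'asz local lemma \cite[Chapter 5]{AS}, for large $\Lambda$ there is an outcome in which none occurs.

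An arbitrary segment of length $L$ is, in its affine parametrization, within $1/H$ of one of the segments $I$. Since $T$ is $2$-Lipschitz, it maps $N_{3/H}(S(F))$ into $N_{6/H}(F)$. The lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lem:slow}}

We construct diffeomorphisms whose derivatives on $E$ have $n-1$ singular values of the prescribed size and one that is $\eps$ times smaller. This fixed anisotropy allows us to change the derivative in the short direction almost without affecting the other directions.

\subsubsection*{The induction}
Let $r_0$ be small. Dividing $\rho(x,r)$ by $\rho(x,r_0)$, which is bounded above and below on $E$, we may assume $\rho(\cdot,r_0)=1$. The constants in \eqref{eq:G1} and \eqref{eq:G2} for $r\le R\le r_0$ can then be taken independent of $r_0$.

An integer $m=m(n)$ is fixed below. Define $p=p(n,\beta)$ by $\Lambda^p=\Delta^{3m+4}$, and put
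\[
r_k=\Lambda^{-pk}r_0,\qquad\theta=\frac1{2p}.
\]
We construct smooth diffeomorphisms $\phi_k$, $k\ge1$, starting from the linear map $\phi_1=P=\operatorname{diag}(1,\dots,1,\eps)$. They satisfy the following conditions for every $x\in E$, with $\rho=\rho(x,r_{k-1})$.
\begin{enumerate}[(I1)]
\item The $n-1$ largest singular values of $D\phi_k(x)$ lie in $[\rho/C_0,C_0\rho]$, and the smallest lies in $[\eps\rho/C_0,C_0\eps\rho]$.
\item $|D^2\phi_k|\le\rho/r_k$ on $B(x,r_k)$.
\end{enumerate}
The constant $C_0$ will depend only on $n$ and the constant in \eqref{eq:G1}. Other constants may depend on $C_0$ unless we say otherwise. They do not depend on $\Lambda$, $k$ or $r_0$, and $\Lambda$ is chosen large in terms of all of them. In particular, \eqref{eq:G2} gives
\begin{equation}\label{eq:ratio}
C_0\le\rho(x,r_k)/\rho(x,r_{k-1})\le\Lambda .
\end{equation}

Suppose that $\phi_k$ has been constructed, and put $d=r_k/\Delta$. Let $\{x_\alpha\}$ be a maximal $d$-separated subset of $E$. Put $B_\alpha=B(x_\alpha,6d)$ and $\rho_\alpha=\rho(x_\alpha,r_k)$. Colour the balls with $m_0(n)$ colours so that balls of the same colour are disjoint, and let $m=(2n-1)m_0$.

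Let $\xi_\alpha$ be a unit vector on which $D\phi_k(x_\alpha)$ attains its smallest singular value. By (I1), (I2) and \eqref{eq:G1}, if $B_\alpha$ meets $B_{\alpha'}$ then
\begin{equation}\label{eq:overlap}
\rho_\alpha\approx\rho_{\alpha'},\qquad \min_\pm|\xi_\alpha\pm\xi_{\alpha'}|\le C\eps .
\end{equation}

For $1\le j\le m+1$ put $t_j=r_k\Delta^{-3j}$ and $s_j=t_j\Delta^{-2}$. Apply Lemma \ref{lem:stir} successively at the scales $s_1,\dots,s_m$, each time to the image of $E$ under the previous mappings. These images are uniformly $\beta$-thin, since the compositions are $2$-bi-Lipschitz. Let $S$ be the composition of all $m$ mappings, and let $F=S(E)$. Then $S=\id$ outside $N_d(E)$, and
\[
|S-\id|\le Cs_1,\qquad\|DS-I\|\le C/\Lambda,\qquad|D^2S|\le C/s_m .
\]
The balls $B(x_\alpha,2d)$ cover $F$. The mappings after the $j$th move points by less than $s_j/H$. Therefore, for $1\le j\le m$,
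\begin{equation}\label{eq:sparse}
\operatorname{length}\big(I\cap N_{s_j/H}(F)\big)\le2\eta Ls_j\quad\text{for every segment $I$ of length $Ls_j$.}
\end{equation}

We modify $\phi_k$ near $F$ in $m$ steps. Let $\Phi$ denote the mapping before step $j$, and on $B_\alpha$ write $A=D\Phi/\rho_\alpha$. We maintain the following bounds at all $x\in F\cap B_\alpha$:
\begin{gather}
\|A\|\le C,\quad |A\xi_\alpha|\le C\eps,\quad \min_{v\perp\xi_\alpha,\,|v|=1}|Av|\ge\frac c\Lambda,\quad \det A\ge c\,\eps\Lambda^{-n},\label{eq:state}\\
|DA|\le C/t_j\quad\text{on }B(x,t_j).\label{eq:reg}
\end{gather}
They hold before the first step by (I1), (I2) and \eqref{eq:ratio}, and then even $\|A\|\le2$. By \eqref{eq:overlap}, it suffices to check them at each point for one of the balls $B_\alpha$ containing it. By \eqref{eq:reg}, the bounds \eqref{eq:state} also hold within distance $2t_j/\Delta$ of $F\cap B_\alpha$, where $A$ differs from a value on $F$ by $O(\eps^5)$.

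\subsubsection*{The form of a step}
Each step uses one colour, and acts separately in the balls $B_\alpha$ of that colour. Fix such a ball and write $\xi=\xi_\alpha$, $t=t_j$ and $s=s_j$. Let $\zeta\colon\R^n\to[0,1]$ be a smooth function, equal to $1$ on $F$ and supported in $N_{t/\Delta}(F)$, with $|D^i\zeta|\le C(\Delta/t)^i$ for $i\le2$. The step adds to $\Phi$ one or two terms of the form
\[
\rho_\alpha\,u\,\zeta\,\widetilde V .
\]
Here $V$ is a vector field on $N_{2t/\Delta}(F)$, vanishing outside $B(x_\alpha,5d)$, with $|V|\le C$ and $|DV|\le C\Lambda^n/t$. The field $\widetilde V$ is its mollification at scale $t/\Delta$. The function $u$ is smooth, with $|D^iu|\le\eps^{-2}s^{1-i}$ for $i=0,1,2$.

Since $s=t/\Delta^2$ and $\Delta=\eps^{-5}$, such a term changes $A$ by
\begin{equation}\label{eq:change}
\zeta\,V\otimes\nabla u+O(\eps^2).
\end{equation}
Its second derivatives are at most $C\rho_\alpha\eps^{-2}/s\le\rho_\alpha/t_{j+1}$. Thus \eqref{eq:reg} is preserved.

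We shall check that the new matrix $A'$ satisfies \eqref{eq:state} at every point where the mapping is changed. The new mapping is then a local diffeomorphism that equals $P$ outside a compact set, and hence a diffeomorphism of $\R^n$.

Let $\nu$ be the unit normal of the hyperplane $A(\xi^\perp)$ with $\nu\cdot A\xi>0$. Let $\mathcal J\ge c\Lambda^{1-n}$ be the $(n-1)$-dimensional Jacobian of $A$ on $\xi^\perp$. By \eqref{eq:state} and Cramer's rule, $\nu$ and the vector $\tau$ defined below are locally $C\Lambda^n$-Lipschitz functions of $A$. This gives the required bound for $DV$ in both kinds of step.

\subsubsection*{Straightening steps}
Let $\omega\colon\R^n\to[0,1]$ be smooth, equal to $1$ on $F$ and supported in $N_{s/H}(F)$, with $|D^i\omega|\le C(H/s)^i$ for $i\le2$. Put
\[
u(x)=\int_0^{Ls}\Big(1-\frac{y}{Ls}\Big)\,\omega(x-y\xi)\,dy .
\]
Then $|u|\le Ls$, $|\nabla u|\le CLH$ and $|D^2u|\le CLH^2/s$. Integration by parts and \eqref{eq:sparse} give
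\[
\partial_\xi u(x)=\omega(x)-\frac1{Ls}\int_0^{Ls}\omega(x-y\xi)\,dy=\omega(x)+O(\eta).
\]

Take $V=\chi\cdot(\eps\nu-A\xi)$, where $\chi$ is a standard cutoff equal to $1$ on $B(x_\alpha,4d)$ and supported in $B(x_\alpha,5d)$. Then $|V|\le C\eps$. Put $z=\zeta\chi\omega\in[0,1]$. Since $\eps LH=\eta$, formula \eqref{eq:change} yields
\begin{equation}\label{eq:W}
A'=A+O(\eta),\qquad A'\xi=(1-z)A\xi+z\eps\nu+O(\eps\eta).
\end{equation}
Compute the determinant in a positive orthonormal basis with last vector $\xi$. The last column is $O(\eps)$, so
\begin{equation}\label{eq:Wdet}
\det A'=(1-z)\det A+z\eps\mathcal J+O(\eps\eta).
\end{equation}
Thus \eqref{eq:state} is preserved.

On $F\cap B(x_\alpha,4d)$ we have $z=1$, and the step changes the normal $\nu$ by $O(\Lambda^n\eta)$. So after the step, and within distance $2t_{j+1}/\Delta$ of this set,
\begin{equation}\label{eq:upright}
A\xi=\eps\nu+O(\eps\Lambda^{-2n}).
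\end{equation}

\subsubsection*{Corrugation steps}
A corrugation step immediately follows a straightening step of the same colour, and depends on a unit vector $e\perp\xi$. Choose smooth $1$-periodic functions $q$ and $\sigma$ of mean zero with
\[
q\ge-\eta,\qquad |q|,|\sigma|\le2,\qquad q^2+\sigma^2\ge1,\qquad |q'|,|\sigma'|\le C/\eta .
\]
For example, let $\sigma$ be a smoothed square wave, equal to $\pm1$ outside two intervals of length $\eta/20$ in each period. Let $q$ be a bump of height $2$ over these intervals, with its mean subtracted.

Let $\tau$ be the unit vector in $A(\xi^\perp)$ that is orthogonal to $A(\xi^\perp\cap e^\perp)$ and has $b=\tau\cdot Ae>0$. By \eqref{eq:state}, $b\ge c/\Lambda$. Let $\chi$ now equal $1$ on $B(x_\alpha,2d)$ and be supported in $B(x_\alpha,3d)$. We add two terms: one with $V=\chi\tau$ and $u=s\int_0^{e\cdot x/s}q$, and one with $V=\chi\nu$ and $u=s\int_0^{e\cdot x/s}\sigma$. Put $z=\zeta\chi$, and evaluate $q$ and $\sigma$ at $e\cdot x/s$. Then
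\begin{equation}\label{eq:K}
A'=A+z\,(q\tau+\sigma\nu)\otimes e+O(\eps^2).
\end{equation}
In particular $A'\xi=A\xi+O(\eps^2)$.

For a unit vector $v$ we have $\tau\cdot Av=b\,(e\cdot v)+O(\eps)$ and $\nu\cdot Av=O(\eps)$. Since $q\ge-\eta$ and $q^2+\sigma^2\ge1$, it follows that
\begin{equation}\label{eq:Kmetric}
|A'v|^2\ge|Av|^2+z^2(e\cdot v)^2-C\eta .
\end{equation}
Where $z>0$, formula \eqref{eq:upright} applies. The $\nu$-component of the change then does not affect the leading term of the determinant, and
\[
\det A'=\eps\mathcal J\,(1+zq/b)+O(\eps\Lambda^{-2n})\ge c\,\eps\Lambda^{1-n}.
\]
Where $z=0$, we have $A'=A+O(\eps^2)$. Thus \eqref{eq:state} is preserved.

\subsubsection*{The order of the steps}
Choose an orthonormal basis $e_1,\dots,e_{n-1}$ of each $\xi_\alpha^\perp$. For each colour in turn, and for $i=1,\dots,n-1$, perform a straightening step and then a corrugation step with $e=e_i$. After this, perform one more straightening step for each colour. This makes $m$ steps. Let $\Phi$ be the resulting mapping.

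Let $x\in F\cap B(x_\alpha,2d)$. In this paragraph the constants do not depend on $C_0$, provided that $\Lambda$ is large. Initially $\|A\|\le2$, and by \eqref{eq:W} and \eqref{eq:K} a step in a ball $B_{\alpha'}$ increases $\|A\|$ by at most $4\rho_{\alpha'}/\rho_\alpha$. Hence $\|A\|\le C_1$ throughout. No step decreases $|Av|^2$ by more than a multiple of $\eta$, and $z=1$ at $x$ in the corrugation steps of $B_\alpha$. By \eqref{eq:Kmetric}, once the corrugations are complete we have
\[
|Av|\ge\tfrac12\quad\text{for all unit vectors }v\perp\xi_\alpha .
\]
Thus $\mathcal J\approx1$ at $x$ in all of the final straightening steps. By \eqref{eq:Wdet}, the final step in $B_\alpha$ makes $\det A\approx\eps$, and the later ones preserve this. So at the end the $n-1$ largest singular values of $A$ lie in $[\frac12,C_1]$, and the smallest is comparable to $\eps$.

Put $\phi_{k+1}=\Phi\circ S$. Since $S(E)=F$ and $\|DS-I\|\le C/\Lambda$, condition (I1) holds for $\phi_{k+1}$ with a constant that does not depend on $C_0$. We take $C_0$ to be this constant. Condition (I2) follows from \eqref{eq:reg} with $j=m+1$ and the bound for $D^2S$, because $r_{k+1}=t_{m+1}/\Delta$. The induction is complete.

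\subsubsection*{The limit}
From now on the constants may depend on $\Lambda$. Outside $N_{r_k/\Delta}(E)$ we have $\phi_{k+1}=\phi_k$. At a point $y$ of $N_{r_k/\Delta}(E)$, with nearest point $x\in E$, all singular values of $D\phi_{k+1}(y)$ are comparable to $\rho(x,r_k)$. This follows from \eqref{eq:state} at points that were modified, and from (I1) and (I2) at the others.

Hence the mappings $P\inv\circ\phi_k$ are $K$-quasiconformal, with $K$ independent of $k$ and $r_0$, and they equal the identity outside $N_{r_0}(E)$. They are eventually constant near each point outside $E$, so they converge to a $K$-quasiconformal homeomorphism $\phi$. By \eqref{eq:G2},
\[
J_\phi(y)\approx\rho(x,d_E(y))^n\qquad\text{for }0<d_E(y)\le r_0 .
\]
Thus $\phi$ is regular off $E$.

A ball $B(x,r)$ with $x\in E$ contains a ball of radius $cr$ on which $d_E\approx r$. By quasisymmetry, $\diam\phi(B(x,r))\approx r\rho(x,r)$. Finally, $K$ does not depend on $r_0$ and $E$ is nowhere dense, so $\phi\to\id$ uniformly as $r_0\to0$. Thus $\phi$ is $\delta$-small if $r_0$ is small enough. \qed

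\section{Proof of Theorem \ref{thm:main}}

A quasiregular mapping $g$ is \emph{balanced along} a compact set $X$ if
\[
\diam g(B(x,r))\approx r\qquad\text{for $x\in X$ and small $r$.}
\]
The following lemma balances a mapping over one porous set without disturbing what was achieved elsewhere. Charts are allowed to be disconnected.

\begin{lemma}\label{lem:balance}
Let $g\colon M\to N$ be a proper non-constant quasiregular mapping that is balanced along a compact, possibly empty, set $X$. Let $E'\subset N$ be porous, and suppose that each of $E'$ and $E=g\inv(E')$ lies in a chart. Then there are compactly supported quasiconformal homeomorphisms $\phi$ and $\psi$, arbitrarily close to the identity, such that $\psi\circ g\circ\phi\inv$ is balanced along $\phi(X\cup E)$.
\end{lemma}

\begin{proof}
Since $g$ is proper, $E'$ has a neighbourhood $V$ such that $V$ and $g\inv(V)$ lie in the given charts. Let $v$ be the weight of Proposition \ref{prop:weight}. Proposition \ref{prop:size}, applied to $v$ along $E'$ and to $g^*v$ along $E$, gives $\psi$ and $\phi$. We extend them by the identity. By quasisymmetry and (Q1), it suffices to prove
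\begin{equation}\label{eq:match}
\diam\phi(B(x,r))\approx\diam\psi(g(B(x,r)))
\end{equation}
for $x\in X\cup E$ and small $r$. Write $B=B(x,r)$ and $\ell(x,r)=\diam g(B)$.

Let $x\in E$. By the area formula, (Q2), and the doubling property \eqref{eq:growth} of $v$,
\[
(\diam\phi(B))^n\approx\int_Bg^*v\approx\int_{g(B)}v\approx\int_{B(g(x),\ell(x,r))}v\approx(\diam\psi(g(B)))^n .
\]

Now let $x\in X\setminus E$, and put $d=\min\{d_E(x),r_1\}$ for a fixed small $r_1$. Since $E$ is the full preimage of $E'$, (Q2) gives $d_{E'}(g(x))\ge c\,\ell(x,d)$. By (Q5) and the regularity of $\phi$ and $\psi$, there are a uniform $c_1>0$ and numbers $\lambda,\lambda'$, depending on $x$, such that
\[
J_\phi\approx\lambda^n\ \text{ on }B(x,c_1d),\qquad J_\psi\approx(\lambda')^n\ \text{ on }B\big(g(x),\ell(x,c_1d)\big).
\]

Suppose first that $r\ge c_1d$. If $d=r_1$, both sides of \eqref{eq:match} are comparable to $1$. Otherwise $x$ is within $r/c_1$ of a point of $E$, and \eqref{eq:match} follows from the previous case and (Q1) for $\phi$ and $\psi\circ g$.

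For $r\le c_1d$, the left side of \eqref{eq:match} is comparable to $\lambda r$. The right side is comparable to $\lambda'\ell(x,r)\approx\lambda'r$, because $g$ is balanced along $X$. The case $r=c_1d$ shows that $\lambda\approx\lambda'$. This proves \eqref{eq:match}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
The mapping $f$ is proper and has finite fibres. So we can cover $Z$ by finitely many open coordinate cubes $Q_1,\dots,Q_m$ such that each $\overline Q_j$ lies in a chart and each $f\inv(\overline Q_j)$ lies in a disjoint union of coordinate balls. We may take the cubes, and the components of their preimages, as small as we like. Put $Q=\bigcup Q_j$.

Let $E_j'$ be obtained from $\overline Q_j$ by removing the interiors of the Whitney cubes of the open set $Q_j\setminus f(B_f)$. It is compact and contains $Y_j=\partial Q_j\cup(f(B_f)\cap\overline Q_j)$. It is also porous. Indeed, $Y_j$ is porous by Lemma \ref{lem:porous}, so every small ball contains a ball $B'$ of comparable radius with $2B'\cap Y_j=\emptyset$. Either $B'$ lies outside $\overline Q_j$, or it contains a ball of comparable radius inside one Whitney cube.

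Apply Lemma \ref{lem:balance} successively to the current images of $E'_1,\dots,E'_m$. These images are porous by Lemma \ref{lem:porous}. They and their preimages stay in their charts if the homeomorphisms are chosen close enough to the identity. We obtain $\phi$ and $\psi$ such that $g=\psi\circ f\circ\phi\inv$ is balanced along the porous set
\[
E=g\inv(E'),\qquad\text{where } E'=\psi(E'_1\cup\dots\cup E'_m).
\]

Put $W=\psi(Q)$. We claim that
\begin{equation}\label{eq:dist}
d_{E'}(g(x))\approx d_E(x)\qquad\text{for }x\in g\inv(W).
\end{equation}
By compactness we may assume that $d=d_E(x)$ is small. Balancedness at a nearest point of $E$ gives the upper bound. Together with (Q1) it also gives $\diam g(B(x,d))\approx d$. The set $g(B(x,d))$ does not meet $E'$, so (Q2) gives the lower bound.

Let $D'$ be a component of $W\setminus E'$. Then $\partial D'\subset E'$, and $\psi\inv(D')$ lies in the interior of a Whitney cube of some $Q_j\setminus f(B_f)$. Over that cube $f$ is a trivial covering. Hence $g$ maps each component $D$ of $g\inv(D')$ homeomorphically onto $D'$, and $\partial D\subset E$. In the finitely many charts these homeomorphisms are uniformly quasiconformal.

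This is the only place where we use $n\ne4$. Let $G_D\colon D\to D'$ be the homeomorphism given by the theorem of Tukia and V\"ais\"al\"a. For almost every $x\in D$, all singular values of $DG_D(x)$ are comparable to
\begin{equation}\label{eq:one}
\frac{\dist(G_D(x),\partial D')}{\dist(x,\partial D)}\approx\frac{d_{E'}(g(x))}{d_E(x)}\approx1,
\end{equation}
uniformly in $D$, by \eqref{eq:dist}.

Define $h\colon M\to M$ by $h=(g|_D)\inv\circ G_D$ on each $D$, and $h=\id$ elsewhere. The mappings $h|_D$ are uniformly quasiconformal, and they move points a uniformly bounded quasihyperbolic distance. Thus $\dist(h^{\pm1}(y),y)\le Cd_E(y)$ for all $y$. It follows that $h$ is a sense-preserving homeomorphism, and that $\dist(h(y),x)\approx\dist(y,x)$ whenever $x\in E$. So the linear dilatation of $h$ is bounded at every point, and $h$ is quasiconformal. It is close to the identity because the sets $D$ are small.

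The mapping
\[
b=g\circ h=\psi\circ f\circ(h\inv\circ\phi)\inv
\]
is quasiregular and equals $G_D$ on each $D$. The set $E$ has measure zero. By \eqref{eq:one}, the singular values of $Db$ are bounded away from zero and infinity almost everywhere on $b\inv(W)=g\inv(W)$. By \cite[Theorem 2.16]{MV}, $b$ is BLD there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication $(i)\Rightarrow(ii)$ and the final assertion are Theorem \ref{thm:proper} with $Z=N$. Sense-preserving BLD-mappings are quasiregular, and quasiregularity is preserved by composition with quasiconformal mappings, so $(ii)\Rightarrow(i)$. The equivalence of $(ii)$ and $(iii)$ is \cite[Theorem 1.1]{Luisto}.
\end{proof}

\begin{remark}\label{rem:four}
The construction of $g$ above works in every dimension, including $n=4$. When $M$ and $N$ are closed, $g$ is balanced along a set containing $B_g$. The linear dilatation of $g$ is bounded in terms of $n$, the dilatation and the local index \cite[II.4]{Rickman}. Hence there is $L$ such that for every $x\in B_g$,
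\[
L\inv\dist(x,y)\le\dist(g(x),g(y))\le L\dist(x,y)\qquad\text{for all $y$ near $x$.}
\]
This is the radiality condition of \cite{Luisto}, which characterizes BLD-mappings among open mappings when it holds at all points. In dimension four we therefore obtain it on the whole branch set. The only missing ingredient is the theorem of Tukia and V\"ais\"al\"a, a statement about homeomorphisms.
\end{remark}

\end{document}
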